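\documentclass[12pt,english]{smfart}
\usepackage{smfenum}
\usepackage{smfthm}
\usepackage{amssymb}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\Fpbar}{\overline{\mathbf{F}}_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\Bb}{\overline{B}}
\newcommand{\Pb}{\overline{P}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\newcommand{\pmat}[1]{\begin{pmatrix}#1\end{pmatrix}}
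\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{On the restriction of supersingular representations to $N\rtimes\mathbf{Z}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11F70, 11F85, 20C08, 20G25, 22E50}
\keywords{Mod $p$ Langlands correspondence, supersingular representations, pro-$p$ Iwahori--Hecke algebra, $(\varphi,\Gamma)$-modules}
\NumberTheoremsIn{subsection}

\begin{document}

\begin{abstract}
Let $G$ be a split semisimple simply connected group over $\Qp$, let $N$ be a maximal unipotent subgroup and let $t$ be an element of the torus which contracts $N$. We show that every supersingular mod $p$ representation $\pi$ of $G$ stays irreducible on $N\rtimes t^{\ZZ}$. Moreover, a map from $\pi$ to a smooth representation of $G$ is $G$-equivariant as soon as it commutes with $N$ and $t$. In the language of $(\varphi,\Gamma)$-modules, one Frobenius suffices in every rank, and $\Gamma$ is redundant. The same holds over every nonarchimedean local field if a finite torus is added, and there is a version for Banach representations.
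\end{abstract}

\begin{altabstract}
Soient $G$ un groupe semi-simple simplement connexe d\'eploy\'e sur $\Qp$, $N$ un sous-groupe unipotent maximal et $t$ un \'el\'ement du tore qui contracte $N$. Toute repr\'esentation supersinguli\`ere $\pi$ de $G$ reste irr\'eductible sur $N\rtimes t^{\ZZ}$, et toute application de $\pi$ dans une repr\'esentation lisse de $G$ qui commute \`a $N$ et \`a $t$ est $G$-\'equivariante. Ceci s'\'etend \`a tout corps local non archim\'edien, quitte \`a ajouter un tore fini, ainsi qu'aux repr\'esentations de Banach.
\end{altabstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

The mod $p$ Langlands correspondence for $\GL_2(\Qp)$ passes through the Borel subgroup. In Colmez' construction \cite{Col}, the operators $1+X$, $\varphi$ and $\Gamma$ of a $(\varphi,\Gamma)$-module correspond to a unipotent matrix, a contracting diagonal matrix and a compact torus. Berger \cite{Ber1,Ber2} identified the representations obtained from irreducible two-dimensional Galois representations with the restrictions of the supersingular representations. These restrictions are therefore irreducible, and they determine the representation of $\GL_2(\Qp)$. Pa\v{s}k\={u}nas \cite{Pas} proved both facts for $\GL_2(F)$ by a direct argument, which was adapted to $\mathrm{U}(2,1)$ by Xu \cite{Xu} and to $\SL_2(F)$ by Das \cite{Das}. Principal series of split groups were treated by Vign\'eras \cite{V08}.

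In \cite{Ber2}, Berger suggested starting from the Borel subgroup in order to look for a correspondence in dimension $n$. The functor of Schneider and Vign\'eras \cite{SV} only depends on the restriction to that subgroup. Breuil's functor \cite{Bre} uses even less, namely the unipotent radical and a single cocharacter. This raises the question of how much of the torus is needed to recover a supersingular representation. We show that over $\Qp$ one element is enough, whatever the rank. This falls short of the correspondence which Berger hoped for: we construct no Galois representation, and we say nothing about the loss of information in the later steps of these functors.

Here is the setting. Let $F$ be a nonarchimedean local field whose residue field $k$ has $q$ elements and characteristic $p$. The coefficient field is $E=\Fpbar$, and \emph{supersingular} means irreducible, admissible and supersingular. Let $G$ be the group of $F$-points of a split semisimple simply connected group, and let $B=TN$ be a Borel subgroup. Fix a \emph{contracting} element $t\in T$, which means that $|\alpha(t)|<1$ for every positive root $\alpha$. We view $T(k)$ as a subgroup of $T$ by means of Teichm\"uller lifts, and we put
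\[
H=\begin{cases} N\rtimes t^{\ZZ} & \text{if $k=\Fp$,}\\ N\rtimes (t^{\ZZ}\times T(k)) & \text{otherwise.}\end{cases}
\]

\begin{enonce*}{Theorem A}
If $\pi$ is a supersingular representation of $G$, then $\pi|_H$ is irreducible.
\end{enonce*}

\begin{enonce*}{Theorem B}
If $\pi$ is a supersingular representation of $G$ and $\pi'$ is any smooth representation of $G$, then $\Hom_H(\pi,\pi')=\Hom_G(\pi,\pi')$.
\end{enonce*}

These are theorems \ref{irred} and \ref{hom}. There is no hypothesis on $p$ or on the weights of $\pi$. The corresponding statements for $B$ follow at once, but $H$ is much smaller than $B$. It contains no nontrivial element of the pro-$p$ part $T_1$ of $T$, and its image in the cocharacter lattice has rank one. If $F=\Qp$ and $t$ is suitably chosen, then $H$ is topologically generated by two elements, so that $\pi$ is determined by two operators (corollary \ref{two}).

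For a reductive group, the subgroup must also be large enough to see twists by characters. The general statement is theorem \ref{reductive}. For $\GL_n(\Qp)$ it gives the following, in which the case $n=2$ and $\xi(x)=\diag(x,1)$ is that of the mirabolic subgroup.

\begin{enonce*}{Theorem C}
Let $\xi(x)=\diag(x^{a_1},\ldots,x^{a_n})$, where $a_1>\cdots>a_n$ and $\sum a_i$ is prime to $n$. Every supersingular representation of $\GL_n(\Qp)$ is irreducible on $N\rtimes\xi(\Qp^\times)$, and it is determined by this restriction and by its central character.
\end{enonce*}

Theorems A and B pass to extensions, even of infinite length, and hence to characteristic zero (theorem \ref{banach}).

\begin{enonce*}{Theorem D}
Assume that $F$ has characteristic zero. Let $\Pi$ be an admissible unitary Banach representation of $G$ such that all irreducible subquotients of its reduction are supersingular. Then every closed $H$-stable subspace of $\Pi$ is $G$-stable, and every continuous $H$-equivariant map from $\Pi$ to a unitary Banach representation of $G$ is $G$-equivariant.
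\end{enonce*}

The proof has two independent parts. In chapter \ref{hecke} we work with $H\cdot T_1$. We carry a vector fixed by a pro-$p$ Iwahori subgroup from alcove to alcove, using only $N$, until it becomes a Hecke eigenvector. Crossing one wall is the rank one computation of \cite{Pas}. The idea of following a supersingular Hecke module along a half-infinite gallery appears in the work of Gro{\ss}e-Kl\"onne \cite{GK}.

In chapter \ref{torus} we get rid of $T_1$, which plays the role of $\Gamma$. If an $H$-equivariant map fails to commute with $T_1$, then its commutators with the opposite unipotent group act like multiplication by functions on the flag variety. This would make $\pi$ behave locally like a parabolic induction, and we show that this is impossible. Chapter \ref{applis} contains the applications.

\section{Hecke eigenvectors and the unipotent radical}
\label{hecke}

The goal of this chapter is to prove theorems A and B with $H$ replaced by $H\cdot T_1$.

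\Subsection{Affine roots}
\label{roots}

Let $\OO$ be the ring of integers of $F$ and $\pp=\varpi\OO$ its maximal ideal. We write $[c]$ for the Teichm\"uller lift of $c\in k$, and we fix an embedding $k\subset E$. Let $T_0=T(\OO)$ and let $T_m$ be the kernel of $T(\OO)\to T(\OO/\pp^m)$, so that $T_0=T(k)\times T_1$. For $m\geq1$, put $H_m=H\cdot T_m$. This is a normal subgroup of finite index of $H_1$. Since $G$ is simply connected, $T$ is the direct product of the images of the simple coroots. The Borel subgroup opposite to $B$ is $\Bb=T\Nb$.

A Chevalley system gives a map $\iota_\alpha:\SL_2(F)\to G$ for every root $\alpha$. An affine root is a pair $a=(\alpha,j)$ with $j\in\ZZ$, and we call $\alpha$ its \emph{direction}. Let $\iota_a$ be the composite of conjugation by $\diag(\varpi^j,1)$ with $\iota_\alpha$, and set
\[
U_a=\iota_a\pmat{1&\OO\\0&1},\qquad y_a(c)=\iota_a\pmat{1&0\\c&1},\qquad s_a=\iota_a\pmat{0&-1\\1&0}.
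\]
We have $y_a(\OO)=U_{-a}$, and we identify $\alpha$ with $(\alpha,0)$. The affine root $(\alpha,j)$ is positive if $j\geq1$, or if $j=0$ and $\alpha>0$. Let $\Delta$ be the set of simple affine roots. It is a disjoint union of connected affine Dynkin diagrams, which we call its \emph{components}. If $J\subset\Delta$ contains no component, then the directions of the elements of $J$ are linearly independent, and the corresponding reflections generate a finite group.

Let $I$ be the pro-$p$ Iwahori subgroup generated by $T_1$ and the $U_a$ with $a>0$. Let $\NN$ be the normalizer of $T$. The quotient $\NN/T_0$ is the affine Weyl group, and $gU_ag^{-1}=U_{ga}$ for $g\in\NN$. Put
\[ N_g=N\cap gIg^{-1},\qquad \Nb_g=\Nb\cap gIg^{-1}. \]
We have the Iwahori decomposition $I=N_1T_1\Nb_1$ and the Iwasawa decomposition $G=N\NN I$. The group $N_g$ is the product, in any order, of its intersections with the root groups. We have $U_a\subset gIg^{-1}$ if and only if $g^{-1}a>0$.

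We say that $a\in\Delta$ is \emph{ascending} for $g\in\NN$ if the direction $-\beta$ of $ga$ is negative, and we then call $g\to gs_a$ a \emph{step}. In this case $N_g\subset N_{gs_a}$, and the two groups differ only in the root group of $\beta$. The elements
\begin{equation}\label{reps}
u_c=g\,y_a([c])\,g^{-1}\qquad(c\in k)
\end{equation}
represent $N_{gs_a}/N_g$.

\begin{lemm}\label{steps}
If $N_g\subset N_h$, then a sequence of steps leads from $g$ to an element of $hT_0$. In particular, for arbitrary $g,h\in\NN$ and all large $n$, such a sequence leads from $t^ng$ to an element of $hT_0$.
\end{lemm}

\begin{proof}
We use induction on the length of $h^{-1}g$. If it is not zero, choose $a\in\Delta$ with $h^{-1}ga<0$, so that $h^{-1}gs_a$ is shorter. If the direction of $ga$ were positive, we would have $U_{ga}\subset N_g\subset N_h$ and hence $h^{-1}ga>0$. So $a$ is ascending for $g$. Since $h^{-1}(-ga)>0$, we still have $N_{gs_a}=U_{-ga}N_g\subset N_h$. The last assertion holds because the groups $N_{t^ng}=t^nN_gt^{-n}$ shrink to $\{1\}$.
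\end{proof}

\Subsection{Hecke operators}
\label{operators}

Let $\pi$ be a smooth representation of $G$. The pro-$p$ Iwahori--Hecke algebra $\HH$ acts on $\pi^I$, and we write this action on the left. It is generated by $T(k)$ and by the operators $\tau_a$ attached to the double cosets $Is_a^{-1}I$ for $a\in\Delta$. These are given by
\begin{equation}\label{tau}
s_a\tau_av=\sum_{c\in k}y_a([c])v .
\end{equation}
We use the following relations, for which we refer to \cite{V16}. If $a$ has direction $\alpha$ and $z\in T(k)$, then
\[ \tau_az=(s_azs_a^{-1})\tau_a,\qquad \tau_a^2=\theta_a\tau_a,\qquad\text{where }\theta_a=\sum_{c\in k^\times}\alpha^\vee([c]). \]
Moreover, the product of the $\tau_a$ along a reduced word only depends on the corresponding element of the affine Weyl group, up to a factor in $T(k)$. Note that $-\theta_a$ is the projector onto the invariants of $\alpha^\vee(k^\times)$.

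If $\psi$ is a character of $\HH$, let $J(\psi)=\{a\in\Delta:\psi(\tau_a)\neq0\}$. We say that $\psi$ is \emph{good} if $J(\psi)$ contains no component of $\Delta$. The next theorem is all that we need to know about supersingular representations in chapters \ref{hecke} and \ref{torus}.

\begin{theo}[Ollivier, Vign\'eras]\label{ov}
If $\pi$ is supersingular, then every simple subquotient of the $\HH$-module $\pi^I$ is a good character.
\end{theo}

\begin{proof}
By \cite[Theorem 5.3]{OV}, an irreducible admissible $\pi$ is supersingular if and only if $\pi^I$ is a supersingular module, if and only if $\pi^I$ has a supersingular subquotient. By \cite[Theorem 5.14]{Oll} and \cite[\S 6]{V17}, a simple module is supersingular if and only if it contains a character of the affine subalgebra which is neither of trivial type nor of sign type on any component. As $G$ is simply connected, the affine subalgebra is $\HH$ itself. Being of sign type on a component means that no $\tau_a$ of that component acts by zero.
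\end{proof}

The first part of the following lemma is the key identity of \cite{Pas}.

\begin{lemm}\label{sltwo}
Let $a\in\Delta$ have direction $\alpha$, and let $v\in\pi^I$ satisfy $\tau_av=0$. Write $v=\sum_{r=0}^{q-2}v_r$, where $\alpha^\vee([c])v_r=c^rv_r$, and let $\Sigma_r=-\sum_{d\in k^\times}d^{-r}y_a([d])$.
\begin{enumerate}
\item We have $s_av_r=\Sigma_rv_r$.
\item If $q=p$ and $r'<r$, then $\Sigma_rv_{r'}=0$.
\end{enumerate}
\end{lemm}

\begin{proof}
The operator $\tau_a$ permutes the eigenspaces of $\alpha^\vee(k^\times)$, so that $\tau_av_r=0$ for all $r$. The action of $\iota_a(\SL_2(\OO))$ on the representation which it generates from $v_r$ factors through $\SL_2(k)$. By \eqref{tau}, we have $s_av_r=-\sum_{c\neq0}s_ay_a([c])v_r$. Assertion (1) follows from the identity
\[ \pmat{0&-1\\1&0}\pmat{1&0\\c&1}=\pmat{1&0\\d&1}\pmat{d^{-1}&-1\\0&d},\qquad d=-c^{-1}. \]

Suppose that $q=p$ and $v_{r'}\neq0$. The principal series of $\SL_2(\Fp)$ have length two, and $v_{r'}$ generates a proper quotient of one of them because $\tau_av_{r'}=0$. This quotient is irreducible. It is not the Steinberg representation, on whose highest weight vector $\tau_a$ is nonzero, so it is $\Sym^{r'}E^2$. Therefore $y_a([d])v_{r'}$ is a polynomial in $d$ of degree at most $r'$. Since $\sum_{d\neq0}d^{i-r}=0$ for $0\leq i<r\leq p-2$, we get (2).
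\end{proof}

\begin{lemm}\label{recur}
Let $v\in\pi^I$ be an eigenvector of $\HH$. If $g,h\in\NN$ and $N_g\subset N_h$, then $hv\in E[N_h]\cdot gv$. In particular, $E[G]\cdot v$ is spanned by the vectors $ut^nv$ with $u\in N$ and $n\geq0$.
\end{lemm}

\begin{proof}
By lemma \ref{steps}, it suffices to treat a step $h=gs_a$. If $\tau_av\neq0$ we use \eqref{tau}, and if $\tau_av=0$ we use lemma \ref{sltwo}(1). In both cases $gs_av$ is a linear combination of the $u_cgv$, with $u_c$ as in \eqref{reps}. For the last assertion, take $g=t^n$ with $n$ large and use $G=N\NN I$.
\end{proof}

\Subsection{Stable subspaces}
\label{stable}

Let $\pi$ be a smooth representation of $G$ and let $\sigma\subset\pi$ be an $H$-stable subspace. For $g\in\NN$, put
\[ M_g=\{v\in\pi^I: gv\in\sigma\}. \]
We have $M_{tg}=M_g$. If $q\neq p$, then $M_g$ is stable under $T(k)$.

\begin{lemm}\label{move}
Let $a\in\Delta$ be ascending for $g$, with direction $\alpha$, and let $v\in M_g$ be nonzero. Then $\tau_av\in M_{gs_a}$. If $\tau_av=0$, then one of the nonzero eigencomponents of $v$ under $\alpha^\vee(k^\times)$ belongs to $M_{gs_a}$.
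\end{lemm}

\begin{proof}
We have $gs_a\tau_av=\sum_cu_cgv\in\sigma$. Suppose that $\tau_av=0$ and let $r$ be maximal with $v_r\neq0$. By lemma \ref{sltwo}, the vector $gs_av_r$ equals $g\Sigma_rv_r$, and it also equals $g\Sigma_rv$ if $q=p$. Now $g\Sigma_rg^{-1}\in E[N]$, and $v_r\in M_g$ if $q\neq p$. So $gs_av_r\in\sigma$ in both cases.
\end{proof}

\begin{prop}\label{walk}
Let $\mm\subset\pi^I$ be an $\HH$-submodule, let $\psi$ be a good character and let $\ell:\mm\to\psi$ be $\HH$-linear. Suppose that $\ell$ is injective on $L_g=M_g\cap\mm$ for all $g\in\NN$, and that some $L_g$ is nonzero. Then there is a nonzero $v\in\mm$ such that $Gv\subset\sigma$.
\end{prop}

\begin{proof}
By lemma \ref{move}, the property $L_g\neq0$ is preserved by steps. It is also preserved by $g\mapsto tg$. Lemma \ref{steps} therefore shows that it holds for some element of every coset in $\NN/T_0$.

Let $J=J(\psi)$. The directions of the elements of $J$ are linearly independent, so some element of the finite Weyl group makes all of them negative. We can thus find $g$ such that $L_g$ contains a nonzero vector $v_0$ and such that all $a\in J$ are ascending for $g$. Let $s_{a_1}\cdots s_{a_m}$ be a reduced word for the longest element of the reflection group of $J$. Each $s_{a_1}\cdots s_{a_{i-1}}a_i$ is a nonnegative combination of elements of $J$, so $a_i$ is ascending for $gs_{a_1}\cdots s_{a_{i-1}}$. Hence
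\[ v_1=\tau_{a_m}\cdots\tau_{a_1}v_0 \]
belongs to $L_{gs_{a_1}\cdots s_{a_m}}$. It is nonzero, because $\ell(v_1)$ is a nonzero multiple of $\ell(v_0)$.

For every $a\in J$, the longest element has a reduced word ending with $s_a$, so that $v_1\in\tau_a\mm$. The space $Q=E[T(k)]\cdot v_1$ is then contained in $\tau_a\mm$, and the quadratic relation gives
\begin{equation}\label{onQ}
\tau_a=\theta_a\quad\text{on $Q$, for all $a\in J$.}
\end{equation}
Among the nonzero vectors of $Q$ which lie in some $L_h$, let $v$ be one with the smallest number of nonzero eigencomponents under $T(k)$.

Suppose that $v\in L_h$ and that $a$ is ascending for $h$, with direction $\alpha$. We claim that $v$ is an eigenvector of $\alpha^\vee(k^\times)$ and that $v\in L_{hs_a}$.
\begin{itemize}
\item If $a\notin J$, then $\tau_av$ is an element of $L_{hs_a}$ killed by $\ell$, so that $\tau_av=0$. By lemma \ref{move}, a nonzero eigencomponent of $v$ under $\alpha^\vee(k^\times)$ lies in $Q\cap L_{hs_a}$. It equals $v$ by minimality.
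\item If $a\in J$, then $-\tau_av$ is an element of $L_{hs_a}$, and it is nonzero because $\ell(v)\neq0$. By \eqref{onQ} it is the component of $v$ fixed by $\alpha^\vee(k^\times)$. Again it equals $v$ by minimality.
\end{itemize}
This proves the claim. By lemma \ref{steps}, every coset in $\NN/T_0$ now contains an $h$ with $v\in L_h$. Each $a\in\Delta$ is ascending for one of these $h$, so $v$ is an eigenvector of $T(k)$, and hence of $T_0$. It follows that $hv\in\sigma$ for all $h\in\NN$. Since $G=N\NN I$, we get $Gv\subset\sigma$.
\end{proof}

\begin{coro}\label{irredone}
A supersingular representation $\pi$ is irreducible on $H_1$.
\end{coro}

\begin{proof}
Let $\sigma\subset\pi$ be $H_1$-stable and let $w\in\sigma$ be nonzero. For $n$ large, $t^nw$ is fixed by $\Nb_1$, so that $It^nw=N_1T_1t^nw\subset\sigma$. As $I$ is a pro-$p$ group, we get $M_1\neq0$.

Among all $g\in\NN$ and all nonzero $v\in M_g$, choose a pair for which $\mm=\HH v$ has the smallest dimension. By theorem \ref{ov}, there is a surjection $\ell$ from $\mm$ onto a good character. A nonzero vector in any $M_h\cap\mm$ generates $\mm$, so it is not killed by $\ell$. By proposition \ref{walk}, the space $\sigma$ contains a nonzero $G$-stable subspace, and hence $\sigma=\pi$.
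\end{proof}

\begin{coro}\label{homone}
If $\pi$ is supersingular and $\pi'$ is smooth, then $\Hom_{H_1}(\pi,\pi')=\Hom_G(\pi,\pi')$.
\end{coro}

\begin{proof}
Let $f\in\Hom_{H_1}(\pi,\pi')$. By theorem \ref{ov}, there is an eigenvector $v\in\pi^I$ with a good character. We first check, as in \cite{Pas}, that $f(v)$ is fixed by $I$. It is fixed by $N_1T_1$. Take $n\geq0$ such that $\Nb_1$ fixes $t^nv$ and $t^nf(v)$. By lemma \ref{recur}, we can write $v=\sum\lambda_iu_it^nv$ with $\lambda_i\in E$ and $u_i\in N_1$. If $y\in\Nb_1$, then $yu_i\in b_i\Nb_1$ for some $b_i\in N_1T_1$, and so
\[ yf(v)=\sum\lambda_ib_it^nf(v)=f\Bigl(\sum\lambda_ib_it^nv\Bigr)=f(yv)=f(v). \]

We now apply proposition \ref{walk} to the graph $\sigma\subset\pi\oplus\pi'$ of $f$. We take $\mm=\HH\cdot(v,f(v))\subset Ev\oplus\pi'^I$, and $\ell$ is the first projection. The injectivity hypothesis holds because $\sigma$ is a graph. We obtain $v'\in\pi'$ such that $f(gv)=gv'$ for all $g\in G$. Since $v$ generates $\pi$, the map $f$ is $G$-equivariant.
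\end{proof}

\section{Removing the compact torus}
\label{torus}

We now pass from $H_1$ to $H$. Throughout the chapter, $\pi$ is supersingular and $v\in\pi^I$ is a fixed eigenvector of $\HH$. Its character is good by theorem \ref{ov}.

\Subsection{Vectors supported in an open set}
\label{support}

We identify $N$ with the open cell $N\Bb/\Bb$ of $G/\Bb$. For $h\in G$, let $S(h)=hI\Bb/\Bb=hN_1\Bb/\Bb$. If $\Omega\subset G/\Bb$ is open, let
\[ Y(\Omega)=\sum_{S(h)\subset\Omega}E\cdot hv\ \subset\ \pi . \]
We have $gY(\Omega)=Y(g\Omega)$ for all $g\in G$. In rank one, subspaces of this kind are used in \cite{Col} and \cite{Hu}.

\begin{lemm}\label{deep}
Let $\Omega\subset N$ be compact and open. If $n$ is large, then $ut^nv\in Y(\Omega)$ for all $u\in\Omega$. Conversely, any given element of $Y(\Omega)$ is a linear combination of the $ut^nv$ with $u\in\Omega$, for every large enough $n$.
\end{lemm}

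\begin{proof}
The first assertion holds because $S(ut^n)=uN_{t^n}$. For the second, suppose that $S(h)\subset\Omega$. For $u_1\in N_1$ we can write $hu_1=us\bar u$, where $u\in\Omega$ and where $s$ and $\bar u$ stay in compact subsets of $T$ and $\Nb$. Choose $m\geq0$ so large that all these $\bar u$ fix $t^mv$, and that $\Omega N_{st^m}=\Omega$ for all these $s$. By lemma \ref{recur}, the vector $hv$ is a combination of the $hu_1t^mv=ust^mv$. By the same lemma, $st^mv\in E[N_{st^m}]\cdot t^nv$ for all large $n$.
\end{proof}

In particular, if $\Omega=\coprod\Omega_i$ is a partition of a compact open subset of $N$ into compact open sets, then $Y(\Omega)=\sum Y(\Omega_i)$. We say that the partition is \emph{free} if this sum is direct. Freeness is preserved when we merge parts, when we intersect all parts with a compact open set, and when we subdivide each part freely. Hence the common refinement of two free partitions is free.

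For a simple root $\alpha$, let $u\mapsto u_\alpha$ be the homomorphism $N\to F$ which sends $\iota_\alpha\smat{1&c\\0&1}$ to $c$ and kills the other root groups. We say that $\alpha$ \emph{splits} $\pi$ if, for every compact open $\Omega\subset N$ and every $j\in\ZZ$, the partition of $\Omega$ according to the value of $u_\alpha$ modulo $\pp^j$ is free.

\begin{prop}\label{nosplit}
No simple root splits $\pi$.
\end{prop}

\begin{proof}
Suppose that $\alpha$ splits $\pi$. Let $\rho$ be the rational function on $G$ given by $\rho(u\bar b)=u_\alpha$ for $u\in N$ and $\bar b\in\Bb$. Let $\Pb\subset G$ be the stabilizer of $\rho$ under right translation. This group contains $\Bb$, so it is a parabolic subgroup. It does not contain the root group of $\alpha$. If $\Phi'$ is the root system of its Levi subgroup, we thus have $\alpha\notin\Phi'$.

Since the character of $v$ is good, the component of $\Delta$ containing $\alpha$ has an element $a$ with $\tau_av=0$. The orbit of the direction of $a$ under the finite Weyl group spans a space containing $\alpha$, so it is not contained in $\Phi'$. This orbit is stable under $-1$. We can therefore choose $g\in\NN$ such that $ga$ has direction $-\beta$, with $\beta>0$ and $\beta\notin\Phi'$. Then $a$ is ascending for $g$. With the notation \eqref{reps}, put
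\[ \Omega=N_{gs_a}=\coprod_{c\in k}u_cN_g . \]
The groups $\Omega$ and $N_g$ differ only in the root group of $\beta$, so that $\Omega\cap\Pb\subset N_g$.

We claim that this partition is free. Let $K$ be a compact open subgroup of $G$ such that $K\Omega\subset N\Bb$. Let $x\in K$ and $j\in\ZZ$. The partition of $\Omega$ according to $\rho(xu)$ modulo $\pp^j$ is free, since $x$ carries it to a partition of $x\Omega\subset G/\Bb$ which is free by hypothesis.

Suppose that $u,u'\in\Omega$ satisfy $\rho(xu)=\rho(xu')$ for all $x\in K$. Since $K$ is Zariski dense in $G$, we get $u^{-1}u'\in\Pb$, and hence $u^{-1}u'\in N_g$. Two points in different cosets of $N_g$ are therefore separated by one of the above free partitions. Such pairs of points form a compact set, so finitely many of these partitions are enough. Their common refinement is free and refines the partition into cosets, which proves the claim.

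By lemmas \ref{recur} and \ref{deep}, we have $gv\in Y(N_g)$, and so $u_cgv\in Y(u_cN_g)$. On the other hand,
\[ \sum_{c\in k}u_cgv=gs_a\tau_av=0. \]
Freeness gives $gv=0$, which is absurd.
\end{proof}

\Subsection{Maps which commute with $N$ and $t$}
\label{main}

The group $T_1$ normalizes $H$, so it acts by conjugation on $\Hom_H(\pi,\pi')$.

\begin{prop}\label{deriv}
Let $\pi'$ be a smooth representation of $G$ and let $D\in\Hom_H(\pi,\pi')$. Suppose that
\[ zDz^{-1}=D+A(z)\qquad(z\in T_1), \]
where $A:T_1\to\Hom_G(\pi,\pi')$ is a homomorphism with open kernel. Then $A=0$.
\end{prop}

\begin{proof}
Suppose that $A\neq0$. Then $A\circ\alpha^\vee$ is nonzero on $1+\pp$ for some simple root $\alpha$. We will show that $\alpha$ splits $\pi$, which contradicts proposition \ref{nosplit}.

Let $m\geq1$ be the largest integer such that $A\circ\alpha^\vee$ is nonzero on $1+\pp^m$. The formula $A_0(c)=A(\alpha^\vee(1+\varpi^m[c]))$ defines a nonzero additive map $A_0:k\to\Hom_G(\pi,\pi')$.

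By left translation and successive subdivision, it suffices to treat the following situation. The set $\Omega\subset N$ is compact and open, we have $u_\alpha\in\pp^j$ for all $u\in\Omega$, and the partition consists of the sets
\[ \Omega_c=\{u\in\Omega:u_\alpha\equiv\varpi^j[c]\bmod\pp^{j+1}\}\qquad(c\in k). \]
Let $e\in k$, let $\eta=\varpi^{m-j}[e]$ and let $x=y_\alpha(\eta)$. The element $x$ normalizes the kernel of $u\mapsto u_\alpha$. For $u\in\Omega$ and $d=1+\eta u_\alpha$, we have
\[ \pmat{1&0\\ \eta&1}\pmat{1&u_\alpha\\0&1}=\pmat{1&u_\alpha/d\\0&1}\pmat{d^{-1}&0\\0&d}\pmat{1&0\\ \eta/d&1}. \]
Hence $xu=u'z\bar u$, where $u'\in N$, $z=\alpha^\vee(d)^{-1}\in T_1$ and $\bar u\in y_\alpha(\eta\OO)$. If $u\in\Omega_c$, then $A(z)=-A_0(ec)$.

Let $n$ be so large that $y_\alpha(\eta\OO)$ fixes both $t^nv$ and $t^nDv$. The element $z$ fixes $v$, and $D$ commutes with $N$ and $t$. We get $xut^nv=u't^nv$ and
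\[ xD(ut^nv)=u't^nzDv=u't^n(D+A(z))v=(D+A(z))(xut^nv). \]
Since $A(z)$ commutes with $x$, this says that
\[ (D-x^{-1}Dx)(ut^nv)=-A_0(ec)(ut^nv)\qquad(u\in\Omega_c). \]
By lemma \ref{deep}, the linear map $D-x^{-1}Dx$ coincides with $-A_0(ec)$ on all of $Y(\Omega_c)$.

Now consider a relation $\sum_cw_c=0$ with $w_c\in Y(\Omega_c)$. Applying $D-x^{-1}Dx$ gives $\sum_cA_0(ec)(w_c)=0$. Since $\pi$ is irreducible and $\End_G(\pi)=E$, the evaluation map $\Hom_G(\pi,\pi')\otimes\pi\to\pi'$ is injective. Choose a linear form $\mu$ on $\Hom_G(\pi,\pi')$ such that $b=\mu\circ A_0$ is nonzero. We obtain
\[ \sum_cb(ec)\,w_c=0 . \]
The space of such relations is therefore stable under multiplication by the functions $c\mapsto b(ec)$, for $e\in k$. As $b$ is additive and nonzero, these functions separate the points of $k$. Together with the constants, they generate the algebra of all functions $k\to E$. Each $w_c$ is then zero, and the partition is free.
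\end{proof}

\begin{theo}\label{hom}
If $\pi$ is supersingular and $\pi'$ is smooth, then $\Hom_H(\pi,\pi')=\Hom_G(\pi,\pi')$.
\end{theo}

\begin{proof}
Let $f\in\Hom_H(\pi,\pi')$, and choose $m\geq1$ such that $T_m$ fixes $f(v)$. For $z\in T_m$ and $u\in N$ we have
\[ f(zut^nv)=f(zuz^{-1}t^nv)=zuz^{-1}t^nf(v)=zf(ut^nv). \]
The $ut^nv$ span $\pi$ by lemma \ref{recur}, so $f$ commutes with $T_m$. Thus $\Hom_H(\pi,\pi')$ is a smooth representation of the pro-$p$ group $T_1$. By corollary \ref{homone}, its subspace of invariants is $\Hom_G(\pi,\pi')$.

If this subspace were proper, the quotient by it would contain a nonzero invariant vector. Let $D$ be a lift of that vector. Then $A(z)=zDz^{-1}-D$ would be a nonzero homomorphism $T_1\to\Hom_G(\pi,\pi')$ with open kernel, contradicting proposition \ref{deriv}.
\end{proof}

\begin{theo}\label{irred}
If $\pi$ is supersingular, then $\pi|_H$ is irreducible.
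\end{theo}

\begin{proof}
Let $w\in\pi$ be nonzero and let $\sigma=E[H]\cdot w$. If $T_m$ fixes $w$, with $m\geq1$, then $\sigma$ is stable under $H_m$. By corollary \ref{irredone} and Clifford's theorem, $\pi$ is semisimple as a representation of $H_m$. There is therefore an $H$-equivariant projector of $\pi$ onto $\sigma$. It is a scalar by theorem \ref{hom}, so that $\sigma=\pi$.
\end{proof}

\begin{rema}
Some hypothesis on $\pi$ is necessary. Principal series are already reducible on $B$, and theorem \ref{hom} fails for the Steinberg representation (see \cite{V08,Pas}). When $k\neq\Fp$, we do not know whether $T(k)$ can be removed from $H$. Without it, theorem \ref{irred} and Clifford's theorem still show that $\pi$ is semisimple of finite length on $N\rtimes t^{\ZZ}$.
\end{rema}

\begin{coro}\label{two}
Let $F=\Qp$. Suppose that the $\alpha(t)$, for $\alpha$ simple, are pairwise distinct, and let $u\in N$ be such that all the $u_\alpha$ are nonzero. Then theorems \ref{hom} and \ref{irred} hold with $H$ replaced by the group generated by $t$ and $u$.
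\end{coro}

\begin{proof}
As the representations are smooth, it is enough to show that this group is dense in $H$. Let $\mathfrak{n}$ be the Lie algebra of $N$. By Vandermonde's determinant, the $\log(t^iut^{-i})$ span $\mathfrak{n}/[\mathfrak{n},\mathfrak{n}]$, so they generate $\mathfrak{n}$. The closed subgroup generated by the $t^iut^{-i}$ for $i\in\ZZ$ is therefore open in $N$. It is normalized by $t$, so it equals $N$.
\end{proof}

A representation of $B$ can be deformed by twisting it with characters of $T$. The next result says that these deformations are independent of those coming from $G$. The extensions are taken among smooth representations, and $\Hom(T,E)$ denotes the smooth additive characters.

\begin{coro}\label{ext}
If $\pi$ is supersingular, then restriction and twisting give an injection
\[ \Ext^1_G(\pi,\pi)\oplus\Hom(T,E)\hookrightarrow\Ext^1_B(\pi,\pi). \]
\end{coro}

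\begin{proof}
For $\chi\in\Hom(T,E)$, let $E_\chi$ be the corresponding self-extension of the trivial character of $B$. Suppose that a self-extension of $\pi$ over $G$ restricts to $\pi\otimes E_\chi$. After replacing $t$ by $t^p$, we may assume that $\chi$ vanishes on $H$. The obvious section $j$ of $\pi\otimes E_\chi\to\pi$ is then $H$-equivariant. By theorem \ref{hom} it is $G$-equivariant, so the extension splits over $G$. In particular $j$ commutes with $T$, which forces $\chi=0$.
\end{proof}

\section{Banach representations and reductive groups}
\label{applis}

It remains to deduce theorems C and D. The d\'evissage follows the pattern of the last section of \cite{Pas}.

\Subsection{Extensions and completions}
\label{devissage}

Let $R$ be a commutative local ring with residue field $E$. We say that a smooth $R[G]$-module is \emph{of supersingular type} if each of its nonzero quotients contains a supersingular $E$-representation. This property passes to quotients and to extensions.

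If $F$ has characteristic zero, then an admissible $E$-representation whose irreducible subquotients are all supersingular is of supersingular type. Indeed, its quotients are admissible, and every nonzero admissible representation has an irreducible subrepresentation.

\begin{theo}\label{type}
Let $\pi$ be a smooth $R[G]$-module of supersingular type.
\begin{enumerate}
\item Every $R[H]$-linear map from $\pi$ to a smooth $R[G]$-module is $G$-equivariant.
\item Every $R[H]$-submodule of $\pi$ is stable under $G$.
\end{enumerate}
\end{theo}

\begin{proof}
(1) Let $f:\pi\to\pi'$ be such a map. Let $\pi_1$ be the largest $G$-submodule of $\pi$ on which $f$ is $G$-equivariant, and let $\sigma_1$ be the graph of $f|_{\pi_1}$. If $\pi_1\neq\pi$, choose $\pi_2\supset\pi_1$ with $\pi_2/\pi_1$ supersingular. The map $w\mapsto(w,f(w))$ induces an $R[H]$-linear map
\[ \pi_2/\pi_1\to(\pi\oplus\pi')/\sigma_1. \]
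Its image is killed by the maximal ideal of $R$, so it is $G$-equivariant by theorem \ref{hom}. The graph of $f|_{\pi_2}$ is then $G$-stable, contradicting the choice of $\pi_1$.

(2) Let $\sigma$ be such a submodule. After dividing by the largest $G$-submodule of $\sigma$, we only need to show that if $\sigma\neq0$, then $\sigma$ contains a nonzero $G$-submodule. By Zorn's lemma, there is a $G$-submodule $\pi_1$ which is maximal subject to $\pi_1\cap\sigma=0$. Choose $\pi_2\supset\pi_1$ with $\pi_2/\pi_1$ supersingular. The map $\sigma\cap\pi_2\to\pi_2/\pi_1$ is injective and nonzero, so it is bijective by theorem \ref{irred}. Its inverse is a $G$-equivariant map $\pi_2/\pi_1\to\pi$ by (1). Hence $\sigma\cap\pi_2$ is $G$-stable.
\end{proof}

\begin{theo}\label{banach}
Assume that $F$ has characteristic zero, and let $L$ be a finite extension of $\Qp$. Let $\Pi$ be an admissible unitary $L$-Banach representation of $G$, with $G$-stable unit ball $\Pi^\circ$. Suppose that all irreducible subquotients of $\Pi^\circ\otimes_{\OO_L}E$ are supersingular. Then every closed $H$-stable subspace of $\Pi$ is $G$-stable, and every continuous $H$-equivariant map from $\Pi$ to a unitary $L$-Banach representation $\Pi'$ of $G$ is $G$-equivariant.
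\end{theo}

\begin{proof}
Let $R$ be the ring of integers of the maximal unramified extension of $L$. Each $(\Pi^\circ/p^n)\otimes_{\OO_L}R$ is of supersingular type. As $R$ is faithfully flat over $\OO_L$, both conclusions of theorem \ref{type} hold for the $\OO_L[G]$-module $\Pi^\circ/p^n$.

If $\Sigma\subset\Pi$ is closed and $H$-stable, then $(\Sigma\cap\Pi^\circ)+p^n\Pi^\circ$ is $G$-stable for all $n$. So is the intersection $\Sigma\cap\Pi^\circ$ of these modules. If $f:\Pi\to\Pi'$ is continuous and $H$-equivariant, we rescale it so that it respects the unit balls. It is then $G$-equivariant modulo $p^n$ for all $n$, and hence $G$-equivariant.
\end{proof}

\Subsection{The case of $\GL_n(\Qp)$}
\label{gln}

Assume that $F$ has characteristic zero. Let $\GG$ be the group of $F$-points of a split connected reductive group, with center $Z$ and Borel subgroup $\mathcal{T}N$. Let $G$ be the group of $F$-points of the simply connected cover of its derived group, and let $\GG^+$ be the image of $G$ in $\GG$. The subgroup $\GG^+Z$ is open, normal and of finite index.

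\begin{theo}\label{reductive}
Let $S\subset\mathcal{T}$ be a subgroup which contains a contracting element, and which contains $\mathcal{T}(k)$ if $k\neq\Fp$. Let $\pi$ be a supersingular representation of $\GG$. Then every $NS$-stable subspace of $\pi$ is stable under $\GG^+S$. If $\pi'$ is a smooth representation of $\GG$ with a central character, then $\Hom_{NS}(\pi,\pi')=\Hom_{\GG^+S}(\pi,\pi')$.
\end{theo}

\begin{proof}
The representation $\pi$ has a central character. By Clifford's theorem, its pullback to $G$ is a finite direct sum of irreducible admissible representations $\pi_i$, which are conjugate under $\GG$.

The results recalled in the proof of theorem \ref{ov} also apply to $\GG$. They give a vector of $\pi$, fixed by the pro-$p$ Iwahori subgroup, on which the affine Hecke subalgebra acts by a supersingular character. The Hecke algebra $\HH$ of $G$ then acts on this vector by a supersingular character, and likewise on its projection to some $\pi_i$. This $\pi_i$ is supersingular by \cite[Theorem 5.3]{OV}. So are its conjugates, because supersingularity is equivalent to supercuspidality (see \cite{OV}). Hence the pullback of $\pi$ to $G$ is of supersingular type.

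Let $s\in S$ be contracting. Some positive power of $s$ is the product of an element $z\in Z$ and of the image of a contracting $t\in T$. Since $E^\times$ is a torsion group, we can pass to a further power and assume that $z$ acts trivially on $\pi$ and $\pi'$. The group $H$ attached to $t$ then acts on $\pi$ and $\pi'$ through elements of $NS$, and theorem \ref{type} gives both assertions.
\end{proof}

\begin{proof}[Proof of theorem C]
Take $\GG=\GL_n(\Qp)$ and $S=\xi(\Qp^\times)$, which contains the contracting element $\xi(p)$. We have $\GG^+=\SL_n(\Qp)$. Since $\sum a_i$ is prime to $n$, we have $\det(SZ)=\Qp^\times$, so that $\GG^+SZ=\GG$. By theorem \ref{reductive}, the restriction of a supersingular representation to $NS$ is irreducible. By the same theorem, an $NS$-isomorphism between two supersingular representations with the same central character is $\GG$-equivariant.
\end{proof}

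\section*{List of notations}

The symbols are grouped by the place where they are introduced.

\begin{itemize}
\item[Introduction:] $F$; $k$; $q$; $E$; $G$; $B$; $T$; $N$; contracting; $t$; $H$;
\item[\S\ref{roots}:] $T_m$; $H_m$; $\Bb$; $\Nb$; direction; $U_a$; $y_a$; $s_a$; $\Delta$; $I$; $\NN$; $N_g$; ascending; step; $u_c$;
\item[\S\ref{operators}:] $\HH$; $\tau_a$; $\theta_a$; $J(\psi)$; good character;
\item[\S\ref{stable}:] $M_g$; $L_g$;
\item[\S\ref{support}:] $S(h)$; $Y(\Omega)$; free partition; $u_\alpha$; $\alpha$ splits $\pi$;
\item[\S\ref{devissage}:] supersingular type;
\item[\S\ref{gln}:] $\GG$; $\GG^+$; $\mathcal{T}$; $Z$.
\end{itemize}

\end{document}
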